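\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Dividing by a level-set: Schauder estimates for ratios of elliptic solutions across singular nodal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the higher order boundary Harnack principle on nodal sets, singular points included, in any dimension and at any order. Let $\phi$ and $u$ solve a second order elliptic equation with $C^{k-1,\alpha}$ leading coefficients, and let $u$ vanish wherever $\phi$ does. If the doubling index of $\phi$ is bounded, then $u/\phi$ is of class $C^{k,\alpha}$, and the estimate depends on the nodal set only through this bound. If the two functions solve different equations, one derivative is lost. Both exponents are optimal. For analytic coefficients, the radius of analyticity of the ratio is uniform in the same sense. To our knowledge, the previous uniform estimates stopped at H\"older continuity in dimension $n\ge3$, and at $C^{1,\alpha}$ in the plane. The proof resembles the $\phi$-FEM of Duprez and Lozinski: $u$ is approximated by products of a polynomial with an approximate level-set, on balls that ignore the geometry of the zero set.
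\end{abstract}

\section{Introduction}
Let $\phi$ and $u$ be two solutions of an elliptic equation in the unit ball $B_1\subset\R^n$, $n\ge2$, the second vanishing on the zero set of the first. The model problem is
\begin{equation}\label{eq:model}
\left\{\begin{array}{ll}
\dv(A\nabla\phi)=\dv(A\nabla u)=0&\text{in } B_1,\\
u=0&\text{on } Z(\phi):=\{\phi=0\}.
\end{array}\right.
\end{equation}
We study the regularity of the ratio $w=u/\phi$. Where $\nabla\phi\neq0$, the nodal set is a hypersurface, and $A\in C^{k-1,\alpha}$ gives $w\in C^{k,\alpha}$ by the higher order boundary Harnack principle \cite{DS,TTV1}. But a nodal set can have singular points, and a regular nodal set can have arbitrarily thin necks, as for $\phi=x_1x_2-\varepsilon$. The question is whether the estimate holds across all of $Z(\phi)$, with a constant depending only on the growth of $\phi$, measured by its frequency or its doubling index. We show that it does.

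Our approach has a parallel in numerical analysis. In the $\phi$-FEM of Duprez and Lozinski \cite{DL}, a function vanishing on $\{\phi=0\}$ is approximated by the product of the level-set with a polynomial, on cells that are not fitted to the zero set. Moreover, the level-set itself is replaced by a piecewise polynomial $\phi_h$. The products then lie in a fixed finite dimensional space on each cell, where compactness gives constants that do not depend on how the zero set cuts the cell.

We do the same on every small ball $B_r(x)$. The mechanism is easiest to see for $A=I$. If $p$ is a polynomial of degree $k$, the error $z=u-p\phi$ is no longer harmonic, but it satisfies
\begin{equation}\label{eq:formal}
\Delta^{k+1}z=0,\qquad z=0\ \text{ on } Z(\phi).
\end{equation}
This equation involves neither $p$ nor $\phi$. However small $z$ is, the normalized error thus stays in a compact family of smooth functions. A limit of such errors can be divided by the limit of the level-sets, and the quotient tells us how to improve $p$ on a smaller ball. For variable coefficients, \eqref{eq:formal} fails and we need an approximate level-set. A Taylor polynomial will not do, since $\phi$ may vanish to an order much higher than its regularity. We use instead a \emph{polyharmonic} function $\phi_r$, whose error is small relative to the size of $\phi$ on $B_r(x)$. The products $p\phi_r$ are again polyharmonic of a fixed order, and they play the role of the finite element functions of \cite{DL}.

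The problem goes back to Mangoubi \cite{Man}, who bounded $\nabla\log|w|$ for planar harmonic functions with the same zeros. Logunov and Malinnikova \cite{LM1,LM2} proved that the ratio of harmonic functions is analytic, and obtained Harnack and derivative estimates in any dimension. For $n\ge3$, their constants depend on the nodal set itself. For Lipschitz $A$, Lin and Lin \cite{LL} proved a Harnack inequality and a H\"older estimate with constants depending only on a frequency bound. Terracini, Tortone and Vita studied $w$ through the degenerate equation $\dv(\phi^2A\nabla w)=0$. They obtained Schauder estimates across the regular part of $Z(\phi)$ \cite{TTV1}, uniform $C^{1,\alpha}$ estimates for $n=2$ \cite{TTV2}, and uniform H\"older estimates in any dimension \cite{TTV3}. Their planar argument uses quasiconformal maps. As far as we know, a uniform gradient estimate for $n\ge3$ has remained open even for the Laplacian, and so has the differentiability of $w$ at singular points when $n\ge3$ and $A$ is smooth but not analytic.

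Several of our ingredients are known. The product ansatz goes back to Kantorovich \cite{KK}. De Silva and Savin \cite{DS} iterate approximations by products $p\phi$ in smooth domains, following the compactness method of Caffarelli \cite{Caf}. Division by harmonic polynomials is due to Brelot and Choquet \cite{BC} and Murdoch \cite{Mur}, and was applied to ratios in \cite{LM1}. The new step is to work with polyharmonic products. It allows arbitrary polynomials $p$ in the iteration, and the Schauder estimates then need neither the equation for $w$ nor any description of the singular set.

The next section contains the assumptions and the main theorem, which is proved in Section 3. Analytic coefficients are treated in Section 4. The examples of Section 5 show that the results are sharp.

\section{Definitions, assumptions, and the main result}
We write $B_r(x)$ for an open ball, $B_r=B_r(0)$, and $\|g\|_D=\sup_D|g|$. The zero set of $g$ is $Z(g)$, and $\PP_\ell$ is the space of real polynomials of degree at most $\ell$. We fix an integer $k\ge1$ and $\alpha\in(0,1)$, and put
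\[ t:=k-1+\alpha. \]
For an integer $j$, the notation $C^{j+\alpha}$ stands for $C^{j,\alpha}$ if $j\ge0$ and for $L^\infty$ if $j<0$. We consider two operators with real coefficients,
\[
Ly=\dv(A\nabla y)+b\cdot\nabla y+cy,\qquad
L'y=\dv(A'\nabla y)+b'\cdot\nabla y+c'y .
\]
By a solution we mean a bounded real weak solution in $H^1_{\rm loc}$.

\begin{assumption}\label{asm:op}
The matrix $A$ is symmetric and, for some $\Lambda\ge1$,
\[
\Lambda^{-1}I\le A\le\Lambda I,\qquad
\|A\|_{C^t(B_1)}+\|b\|_{C^{t-1}(B_1)}+\|c\|_{C^{t-2}(B_1)}\le\Lambda .
\]
The same holds for $A',b',c'$.
\end{assumption}

\begin{assumption}\label{asm:dbl}
The function $\phi\not\equiv0$ solves $L\phi=0$ in $B_1$ and, for some $N\ge1$,
\begin{equation}\label{eq:dbl}
\|\phi\|_{B_{2r}(x)}\le2^N\|\phi\|_{B_r(x)}\qquad\text{whenever } B_{2r}(x)\subset B_1 .
\end{equation}
\end{assumption}

Both assumptions are preserved when a ball contained in $B_1$ is rescaled to $B_1$.

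\begin{remark}\label{rem:GL}
Assumption \ref{asm:dbl} is the usual frequency bound. Suppose that $A$ is Lipschitz, which is automatic for $k\ge2$, and that the equation holds in $B_2$. By the doubling estimates of Garofalo and Lin \cite{GL}, \eqref{eq:dbl} then holds with $N$ depending only on $n$, the bounds on the coefficients, and $\|\phi\|_{B_2}/\|\phi\|_{B_1}$. In particular, every nontrivial solution satisfies it locally. For coefficients that are only H\"older continuous, unique continuation can fail and \eqref{eq:dbl} is a real restriction.
\end{remark}

\begin{theorem}\label{th:main}
Let Assumptions \ref{asm:op} and \ref{asm:dbl} hold, and let $u$ solve $L'u=0$ in $B_1$ with $Z(\phi)\subset Z(u)$. Then $u=\phi w$ for a unique continuous function $w$ on $B_1$, and
\begin{equation}\label{eq:est1}
\|w\|_{C^{k-1,\alpha}(B_{1/2})}\le C\,\frac{\|u\|_{B_1}}{\|\phi\|_{B_1}} .
\end{equation}
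If $L'=L$, then
\begin{equation}\label{eq:est2}
\|w\|_{C^{k,\alpha}(B_{1/2})}\le C\,\frac{\|u\|_{B_1}}{\|\phi\|_{B_1}} .
\end{equation}
If $L'=L=\dv(A\nabla\,\cdot\,)$ and $Z(u)=Z(\phi)$, then $w$ has no zeros in $B_{1/2}$ and
\begin{equation}\label{eq:est3}
\big\|\log\big(w/w(0)\big)\big\|_{C^{k,\alpha}(B_{1/2})}\le C .
\end{equation}
The constant $C$ depends only on $n,k,\alpha,\Lambda$ and $N$.
\end{theorem}

\begin{remark}
Estimate \eqref{eq:est3} contains Mangoubi's inequality $|\nabla\log|w||\le C$, in any dimension and with a constant that depends on the nodal set only through $N$. By Remark \ref{rem:GL}, estimate \eqref{eq:est1} shows that $w$ is $C^\infty$ whenever $L$ and $L'$ have smooth coefficients and $\phi\not\equiv0$. This applies, for instance, to two Laplace eigenfunctions with $Z(\phi)\subset Z(u)$ on a connected smooth Riemannian manifold, whatever their eigenvalues.
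\end{remark}

\section{Proof of the \emph{a priori} estimates}
We begin with a division lemma for harmonic level-sets, which replaces the Hardy inequality of \cite{DL}. We then construct the approximate level-set, prove a one-step improvement of the approximation by products, and iterate it.

Constants in this section depend only on $n,k,\alpha,\Lambda,N$ unless stated otherwise. A constant symmetric matrix $S$ is called \emph{admissible} if $\Lambda^{-1}I\le S\le\Lambda I$, and we put $\Delta_S=\dv(S\nabla\,\cdot\,)$.

\subsection{A Hardy-type division lemma}
The first lemma is classical \cite{BC,Mur}, and we recall its proof.

\begin{lemma}\label{lem:BC}
Let $S$ be admissible and let $P\ne0$ be a homogeneous polynomial with $\Delta_SP=0$. Then
\begin{itemize}
\item[(a)] no nonconstant factor of $P$ is nonnegative on $\R^n$;
\item[(b)] every polynomial that vanishes on $Z(P)$ is a multiple of $P$.
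\end{itemize}
\end{lemma}
\begin{proof}
After a linear change of variables, $S=I$. Suppose that $P=VQ$ with $V\ge0$ nonconstant. Both factors are homogeneous. On the unit sphere, $P$ is orthogonal to all polynomials of lower degree, so that $0=\int_{\partial B_1}PQ=\int_{\partial B_1}VQ^2$. This forces $VQ^2\equiv0$, a contradiction, and proves (a).

By (a), $P$ has no repeated factor and each irreducible factor changes sign. An irreducible real polynomial that changes sign divides every polynomial vanishing on its real zeros \cite[Theorem 4.5.1]{BCR}. This gives (b).
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $\psi\not\equiv0$ satisfy $\Delta_S\psi=0$ on a connected open set, with $S$ admissible. If continuous functions $\psi_j$ converge to $\psi$ locally uniformly, then every zero of $\psi$ is a limit of zeros of $\psi_j$.
\end{lemma}
\begin{proof}
By the strong maximum principle and analyticity, $\psi$ takes both signs in every small ball centered at one of its zeros. So does $\psi_j$ for large $j$.
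\end{proof}

The next lemma is a finite order form of the division argument in \cite{LM1}. The numerator need not solve any equation.

\begin{lemma}\label{lem:div}
Let $\psi\not\equiv0$ satisfy $\Delta_S\psi=0$ in $B_{1/2}$, with $S$ admissible, and let $z\in C^\infty(B_{1/2})$ vanish on $Z(\psi)$. For every $\ell\ge0$ there is $q\in\PP_\ell$ such that
\[
\|z-q\psi\|_{B_\theta}=O(\theta^{\ell+1})\,\|\psi\|_{B_\theta}\qquad\text{as }\theta\to0,
\]
with a constant that may depend on $z$ and $\psi$.
\end{lemma}
\begin{proof}
Let $P$ be the lowest nonzero homogeneous term of the Taylor series of $\psi$ at $0$, and let $d\ge0$ be its degree. Then $\Delta_SP=0$, and $\|\psi\|_{B_\theta}$ is comparable to $\theta^d$. It is thus enough to find $q\in\PP_\ell$ with $z-q\psi=O(|x|^{d+\ell+1})$.

Start with $q=0$. If the current $q$ does not have this property, let $Q$ be the lowest nonzero homogeneous Taylor term of $z-q\psi$. Its degree is some $j\le d+\ell$. Let $\xi\in Z(P)$. Since $\rho^{-d}\psi(\rho\,\cdot)\to P$ as $\rho\to0$, Lemma \ref{lem:zeros} gives points $\xi_\rho\to\xi$ with $\psi(\rho\xi_\rho)=0$. Hence
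\[ Q(\xi)=\lim_{\rho\to0}\rho^{-j}(z-q\psi)(\rho\xi_\rho)=0 . \]
By Lemma \ref{lem:BC}(b), $Q=q'P$ with $q'$ homogeneous of degree $j-d\le\ell$. Replacing $q$ by $q+q'$ raises the vanishing order of $z-q\psi$. The process stops after finitely many steps.
\end{proof}

\subsection{Some lemmas on products with the level-set}
We use the interior Schauder estimate \cite[Section 8.11]{GT}: if $Ly=0$ or $L'y=0$ in $B_r(x)\subset B_1$, then
\begin{equation}\label{eq:sch}
\|y(x+r\,\cdot)\|_{C^{1,\alpha}(B_{3/4})}\le C\|y\|_{B_r(x)} .
\end{equation}
For $|x|\le1/2$ we have $B_{1/4}\subset B_{1/2}(x/2)$ and $B_{1/4}(x/2)\subset B_{1/2}(x)$. Hence \eqref{eq:dbl} gives $\|\phi\|_{B_1}\le8^N\|\phi\|_{B_{1/2}(x)}$, and then
\begin{equation}\label{eq:low}
\|\phi\|_{B_r(x)}\ge(r/8)^N\|\phi\|_{B_1}\qquad\text{for }|x|\le1/2,\ 0<r\le1/2 .
\end{equation}
Similarly, \eqref{eq:dbl} prevents $\phi$ from vanishing identically on any ball.

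\begin{lemma}\label{lem:prod}
There is $\kappa>0$ such that every ball $B=B_r(x)\subset B_1$ contains a ball of radius $\kappa r$ on which $|\phi|\ge2^{-N-1}\|\phi\|_B$. Consequently,
\begin{equation}\label{eq:prod}
\|q\|_B\,\|\phi\|_B\le C\|q\phi\|_B\qquad\text{for all }q\in\PP_k .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:dbl}, some $y\in\overline{B_{r/2}(x)}$ satisfies $|\phi(y)|\ge2^{-N}\|\phi\|_B$. By \eqref{eq:sch}, $|\nabla\phi|\le C\|\phi\|_B/r$ on $B_{3r/4}(x)$. The ball $B_{\kappa r}(y)$ is therefore suitable for $\kappa$ small enough. Inequality \eqref{eq:prod} follows because $\|q\|_B\le C\|q\|_{B_{\kappa r}(y)}$ on $\PP_k$.
\end{proof}

We now construct the approximate level-set. The identity
\[
\Delta_S^{j+1}(x_ig)=x_i\Delta_S^{j+1}g+2(j+1)\big(S\nabla\Delta_S^jg\big)_i
\]
gives, by induction on the degree,
\begin{equation}\label{eq:poly}
\Delta_S^jg=0\ \text{ and }\ p\in\PP_\ell\quad\Longrightarrow\quad\Delta_S^{j+\ell}(pg)=0 .
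\end{equation}

\begin{lemma}\label{lem:approx}
Let $Ly=0$ in $B_r(x)\subset B_1$ and $S=A(x)$. There are smooth functions $\bar y_r$ and $y_r$ on $B_{r/2}(x)$ such that
\begin{align}
\Delta_S\bar y_r&=0,&\|y-\bar y_r\|_{B_{r/2}(x)}&\le Cr^\alpha\|y\|_{B_r(x)},\label{eq:app1}\\
\Delta_S^{k^2}y_r&=0,&\|y-y_r\|_{B_{r/2}(x)}&\le Cr^t\|y\|_{B_r(x)}.\label{eq:app2}
\end{align}
The same holds for $L'$, with $A'(x)$ in place of $S$.
\end{lemma}
\begin{proof}
Normalize $\|y\|_{B_r(x)}=1$ and set $Y(\xi)=y(x+r\xi)$. Then
\[
\dv\big(A(x+r\xi)\nabla Y\big)+r\,b(x+r\xi)\cdot\nabla Y+r^2c(x+r\xi)\,Y=0 .
\]
Define the size of an operator $K=\dv(E\nabla\,\cdot\,)+F\cdot\nabla+H$ by
\[
|K|=\|E\|_{C^\alpha(B_{1/2})}+\|F\|_{L^\infty(B_{1/2})}+\|H\|_{L^\infty(B_{1/2})}.
\]
Split $A$, $b$, $c$ into their Taylor polynomials at $x$, of degrees $k-1$, $k-2$, $k-3$ respectively, and the remainders. A polynomial of negative degree is understood to be zero. By Assumption \ref{asm:op}, the equation becomes
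\[
\Delta_SY+DY+RY=0,\qquad |D|\le Cr,\qquad |R|\le Cr^t,
\]
where the coefficients of $D$ belong to $\PP_{k-1}$.

Let $G$ be the inverse of $\Delta_S$ on $B_{1/2}$ with zero Dirichlet data. The global Schauder estimate \cite[Theorems 8.33 and 8.34]{GT} gives
\[
\|GKg\|_{C^{1,\alpha}(B_{1/2})}\le C|K|\,\|g\|_{C^{1,\alpha}(B_{1/2})} .
\]
Define
\[
Y_0=0,\qquad Y_{j+1}=Y+G\big(D(Y-Y_j)+RY\big).
\]
Then $\Delta_SY_{j+1}=-DY_j$. By induction and \eqref{eq:poly}, $Y_j$ is smooth in $B_{1/2}$ and $\Delta_S^{jk}Y_j=0$. Also $\Delta_SY_1=0$.

The errors $e_j=\|Y-Y_j\|_{C^{1,\alpha}(B_{1/2})}$ satisfy $e_0\le C$ by \eqref{eq:sch}, and $e_{j+1}\le Cre_j+Cr^t$. Since $\alpha\le t<k$ and $r\le1$, we get $e_1\le Cr^\alpha$ and $e_k\le Cr^t$. Scaling $Y_1$ and $Y_k$ back gives $\bar y_r$ and $y_r$.
\end{proof}

We prove \eqref{eq:est1} and \eqref{eq:est2} together. From now on,
\[
\ell=k-1\ \text{ for \eqref{eq:est1}},\qquad \ell=k\ \text{ for \eqref{eq:est2}},\qquad s=\ell+\alpha,\qquad m=k^2+k .
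\]
In particular, $L'=L$ whenever $\ell=k$. The following consistency estimate is the substitute for \eqref{eq:formal}.

\begin{lemma}\label{lem:cons}
Let $B=B_r(x)\subset B_1$, $S=A(x)$, $S'=A'(x)$ and $p\in\PP_\ell$. There is a smooth function $g$ on $B_{r/2}(x)$ such that $(\Delta_S\Delta_{S'})^mg=0$ and
\[
\|u-p\phi-g\|_{B_{r/2}(x)}\le Cr^\alpha\|u-p\phi\|_B+Cr^s\|p\|_{B_1}\|\phi\|_B .
\]
\end{lemma}
\begin{proof}
Put $a=0$ if $\ell=k-1$, and $a=p(x)$ if $\ell=k$. In both cases $y=u-a\phi$ solves $L'y=0$, and
\[
\|p-a\|_B\le Cr^{s-t}\|p\|_{B_1},
\]
because $s-t$ equals $0$ in the first case and $1$ in the second. Since $u-p\phi=y-(p-a)\phi$, it follows that
\[
\|y\|_B\le\|u-p\phi\|_B+Cr^{s-t}\|p\|_{B_1}\|\phi\|_B .
\]
Take $y_r$ and $\phi_r$ from \eqref{eq:app2}, for $L'$ and $L$ respectively, and set
\[ g=y_r-(p-a)\phi_r . \]
The operators $\Delta_S$ and $\Delta_{S'}$ commute, so $(\Delta_S\Delta_{S'})^mg=0$ by \eqref{eq:poly}. Moreover,
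\[
\|u-p\phi-g\|_{B_{r/2}(x)}\le Cr^t\|y\|_B+Cr^t\|p-a\|_B\|\phi\|_B .
\]
We conclude by the two bounds above and $r^t\le r^\alpha$.
\end{proof}

\subsection{Improvement of the approximation on a smaller ball}
In the next lemma, the ratio $\theta$ is allowed to depend on the functions, within a fixed range. This is why the qualitative Lemma \ref{lem:div} suffices.

\begin{lemma}\label{lem:step}
There is $\delta\in(0,1/4)$ with the following property. Let $\psi$ and $z$ be continuous on $B_{1/2}$, with
\[
|\psi|\le1,\qquad |z|\le1,\qquad\|\psi\|_{B_{1/4}}\ge4^{-N},\qquad Z(\psi)\subset Z(z).
\]
Suppose that there are admissible $S,S'$ and smooth functions $h,g$ on $B_{1/2}$ such that
\[
\Delta_Sh=0,\qquad(\Delta_S\Delta_{S'})^mg=0,\qquad|\psi-h|\le\delta,\qquad|z-g|\le\delta .
\]
Then there are $\theta\in[\delta,1/4]$ and $q\in\PP_\ell$ with $\|q\|_{B_1}\le1/\delta$ such that
\[
\|z-q\psi\|_{B_\theta}\le\theta^s\|\psi\|_{B_\theta}.
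\]
\end{lemma}
\begin{proof}
Otherwise, for each $\delta=1/j$ with $j\ge5$, there is a counterexample $\psi_j,z_j,S_j,S_j',h_j,g_j$. The functions $h_j$ and $g_j$ are bounded by $2$. They solve equations of fixed order with bounded constant coefficients, uniformly elliptic in $j$. By interior estimates, all their derivatives are locally bounded, uniformly in $j$.

Along a subsequence, therefore, $S_j\to S$, while $\psi_j\to\psi$ and $z_j\to z$ locally uniformly in $B_{1/2}$. The limit $z$ is smooth, $\Delta_S\psi=0$, and $\|\psi\|_{B_{1/4}}\ge4^{-N}$. By Lemma \ref{lem:zeros}, $z$ vanishes on $Z(\psi)$.

Since $s<\ell+1$, Lemma \ref{lem:div} provides $q\in\PP_\ell$ and $\theta\in(0,1/4]$ with
\[ \|z-q\psi\|_{B_\theta}<\theta^s\|\psi\|_{B_\theta}. \]
This strict inequality also holds for $z_j$ and $\psi_j$ when $j$ is large. For large $j$ we also have $\theta\ge1/j$ and $\|q\|_{B_1}\le j$. This contradicts the choice of the sequence.
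\end{proof}

\subsection{Proof of the Schauder estimates in Theorem \ref{th:main}}
We may assume that $\|\phi\|_{B_1}=1$ and $\|u\|_{B_1}\le1$. Let $r_0\in(0,1/4]$ be chosen below, and put $M=r_0^{-s}(8/r_0)^N$.

\medskip\noindent\textbf{Step 1.} Fix $x$ with $|x|\le1/2$. We construct radii $r_j$ with $r_{j+1}/r_j\in[\delta,1/4]$ and polynomials $p_j\in\PP_\ell$, with $p_0=0$, such that
\begin{align}
\|u-p_j\phi\|_{B_{r_j}(x)}&\le Mr_j^s\|\phi\|_{B_{r_j}(x)},\label{eq:it1}\\
\|p_{j+1}-p_j\|_{B_\rho(x)}&\le C_0Mr_j^\alpha\rho^\ell\qquad\text{for all }\rho\ge r_j .\label{eq:it2}
\end{align}
Here $C_0$ is chosen so that $\|q\|_{B_R}\le C_0R^\ell$ for all $R\ge1$ and all $q\in\PP_\ell$ with $\|q\|_{B_1}\le1/\delta$.

For $j=0$, \eqref{eq:it1} follows from \eqref{eq:low}. Suppose that $r_j$ and $p_j$ have been constructed. Summing \eqref{eq:it2} over the previous indices, with $\rho=3/2$, gives
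\begin{equation}\label{eq:pj}
\|p_j\|_{B_1}\le CMr_0^\alpha .
\end{equation}
Define
\[
\psi(\xi)=\frac{\phi(x+r_j\xi)}{\|\phi\|_{B_{r_j}(x)}},\qquad
z(\xi)=\frac{(u-p_j\phi)(x+r_j\xi)}{Mr_j^s\|\phi\|_{B_{r_j}(x)}} .
\]
Both functions are bounded by $1$, we have $Z(\psi)\subset Z(z)$, and $\|\psi\|_{B_{1/4}}\ge4^{-N}$ by \eqref{eq:dbl}. After rescaling, \eqref{eq:app1} and Lemma \ref{lem:cons} give functions $h$ and $g$ that solve the equations of Lemma \ref{lem:step} and satisfy
\[
\|\psi-h\|_{B_{1/2}}+\|z-g\|_{B_{1/2}}\le Cr_j^\alpha+\frac{C\|p_j\|_{B_1}}{M}\le C_1r_0^\alpha .
\]
The constant $C_1$ does not depend on $x$, $j$ or $r_0$. We now fix $r_0$ so that $C_1r_0^\alpha\le\delta$. Lemma \ref{lem:step} provides $\theta$ and $q$, and we set
\[
r_{j+1}=\theta r_j,\qquad p_{j+1}=p_j+Mr_j^s\,q\Big(\frac{\cdot-x}{r_j}\Big).
\]
Then \eqref{eq:it2} holds for $j$ and \eqref{eq:it1} holds for $j+1$. From now on, $r_0$ and $M$ are absorbed into the constants.

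\medskip\noindent\textbf{Step 2.} By \eqref{eq:it2} and \eqref{eq:pj}, the $p_j$ converge to some $p^x\in\PP_\ell$ with
\[
\|p^x\|_{B_1}\le C,\qquad
\|p^x-p_j\|_{B_{r_j}(x)}\le Cr_j^\ell\sum_{i\ge j}r_i^\alpha\le Cr_j^s .
\]
Given $0<r\le r_0$, choose $j$ with $r_{j+1}<r\le r_j$. Since $r_j\le r/\delta$, the last bound together with \eqref{eq:it1} and \eqref{eq:dbl} yields
\begin{equation}\label{eq:exp}
\|u-p^x\phi\|_{B_r(x)}\le Cr^s\|\phi\|_{B_r(x)} .
\end{equation}
Put $w(x)=p^x(x)$. Letting $r\to0$ in \eqref{eq:exp} gives $u(x)=w(x)\phi(x)$.

\medskip\noindent\textbf{Step 3.} Let $x,y\in\overline{B_{1/2}}$ with $0<\rho:=|x-y|\le r_0/2$. Then
\[ B_\rho(x)\subset B_{2\rho}(y)\subset B_{4\rho}(x)\subset B_1 . \]
Applying \eqref{eq:exp} at both points, and then \eqref{eq:dbl}, we get
\[
\|(p^x-p^y)\phi\|_{B_\rho(x)}\le C\rho^s\|\phi\|_{B_\rho(x)} .
\]
Inequality \eqref{eq:prod} removes the level-set and gives $\|p^x-p^y\|_{B_\rho(x)}\le C\rho^s$. By the inverse inequalities for polynomials,
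\[
|\partial^\beta(p^x-p^y)(x)|\le C|x-y|^{s-|\beta|}\qquad\text{for }|\beta|\le\ell .
\]
For $|x-y|>r_0/2$, this follows from the uniform bound on the $p^x$. These are Whitney's conditions \cite[Chapter VI, \S2]{St}. They imply that $w\in C^{\ell,\alpha}(\overline{B_{1/2}})$, with Taylor polynomial $p^x$ at $x$ and with norm at most $C$. This proves \eqref{eq:est1} and \eqref{eq:est2}.

Applying the result in smaller balls defines a continuous $w$ on all of $B_1$. It is unique because $Z(\phi)$ has empty interior. \qed

\subsection{Proof of the logarithmic estimate in Theorem \ref{th:main}}
Now $L'=L=\dv(A\nabla\,\cdot\,)$ and $Z(u)=Z(\phi)=:Z$. We show that $u$ also satisfies a doubling condition, so that the two functions can be exchanged. For Lipschitz coefficients this fact is due to Lin and Lin \cite{LL}; see also \cite{LM2}. We give a proof in the same spirit under our assumptions. We already know that $W=|w|$ is continuous in $B_1$, and it is positive outside $Z$.

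\medskip\noindent\textbf{Step 1.} We claim that there are $r_*\in(0,1/4)$ and $C_*>1$ such that, for $|x|\le3/4$, $r\le r_*$ and $y,y'\in\overline{B_r(x)}$,
\begin{equation}\label{eq:good}
\min\big(|\phi(y)|,|\phi(y')|\big)\ge16^{-N}\|\phi\|_{B_r(x)}
\quad\Longrightarrow\quad W(y)\le C_*W(y').
\end{equation}
Suppose not, and take counterexamples with $r_j\to0$ and $W_j(y_j)/W_j(y_j')\to\infty$. Rescale their balls to $B_1$ and normalize $\|\phi_j\|_{B_1}=1$. By \eqref{eq:dbl} and \eqref{eq:sch}, a subsequence of $\phi_j$ converges in $C^1_{\rm loc}(\R^n)$ to a solution of $\Delta_S\psi=0$, with $S$ admissible. We may also assume that $y_j$ and $y_j'$ converge, and $\psi\ne0$ at their limits.

The analytic set $\Sigma=\{\psi=0,\ \nabla\psi=0\}$ has dimension at most $n-2$. Otherwise $\psi$ would have zero Cauchy data on a piece of analytic hypersurface and would vanish identically. The two limit points can thus be joined by a path in $\R^n\setminus\Sigma$. Every point $\xi$ of this path has a neighborhood $U$ on which
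\[ \sup_UW_j\le C_\xi\inf_UW_j\qquad\text{for all large }j . \]
If $\psi(\xi)\ne0$, this follows from the Harnack inequality for $|\phi_j|$ and $|u_j|$. If $\psi(\xi)=0$, then in a fixed cylinder around $\xi$ the sets $Z(\phi_j)$ are uniformly Lipschitz graphs whose distance to $\xi$ tends to zero. On each side of the graph, $|\phi_j|$ and $|u_j|$ are positive solutions that vanish on it. The boundary Harnack inequality in Lipschitz domains \cite{CFMS} bounds $\sup W_j/\inf W_j$ on each side, in a smaller cylinder. The continuity of $W_j$ links the two sides.

Finitely many such neighborhoods cover the path. Hence $W_j(y_j)/W_j(y_j')$ is bounded, a contradiction.

\medskip\noindent\textbf{Step 2.} Let $|x|\le5/8$ and $r\le\bar r:=\min(r_*/8,1/100)$. Let $x^*$ be a maximum point of $|\phi|$ on $\overline{B_r(x)}$. For $y\in B_{3r}(x)\setminus Z$, put
\[ \rho=\rho(y)=\min\big(r,\tfrac12\dist(y,Z)\big), \]
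and let $J$ be the integer with $4r\le2^J\rho<8r$. For $0\le i\le J$, let $y_i$ be a maximum point of $|\phi|$ on $\overline{B_{2^i\rho}(y)}$.

The Harnack inequality in $B_{2\rho}(y)$ gives $W(y)\le CW(y_0)$. By \eqref{eq:dbl}, we can apply \eqref{eq:good} to the pair $y_i,y_{i+1}$ in $B_{2^{i+1}\rho}(y)$. We can also apply it to $y_J,x^*$ in $B_{2^J\rho}(y)$, since $B_r(x)\subset B_{2^J\rho}(y)\subset B_{16r}(x)$. Thus $W(y)\le CC_*^{J+1}W(x^*)$. As $|\phi(y)|\le4^N|\phi(x^*)|$, we obtain
\begin{equation}\label{eq:carl}
|u(y)|\le C\big(r/\rho(y)\big)^\gamma|u(x^*)|,\qquad\gamma=\log_2C_* .
\end{equation}

By Lemma \ref{lem:prod}, there is an integer $K\ge2$ with the following property. If a cube contained in $B_1$ is cut into $K^n$ equal subcubes, then one of them is at a distance from $Z$ at least equal to its side. Start with the cube of side $6r$ centered at $x$, discard such a subcube, and repeat in the others. After $i$ steps, the remaining cubes have volume $(1-K^{-n})^i(6r)^n$, and they contain all points of $B_{3r}(x)$ at distance less than $6rK^{-i}$ from $Z$. So, for some $\sigma>0$,
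\[
\big|\{y\in B_{3r}(x):\rho(y)<\tau r\}\big|\le C\tau^\sigma r^n\qquad\text{for }0<\tau\le1 .
\]
With $\varepsilon=\sigma/(2\gamma)$, estimate \eqref{eq:carl} then gives
\[ \int_{B_{3r}(x)}|u|^\varepsilon\le Cr^n|u(x^*)|^\varepsilon . \]
The local boundedness estimate for solutions holds with any positive exponent \cite[Theorem 4.1]{HL}. Hence
\[
\|u\|_{B_{2r}(x)}\le C|u(x^*)|\le C\|u\|_{B_r(x)} .
\]

\medskip\noindent\textbf{Step 3.} Let $|x|\le1/2$, $B=B_{\bar r}(x)$ and $B'=B_{\bar r/2}(x)$. By Step 2, $u$ satisfies Assumption \ref{asm:dbl} in $B$, with a controlled exponent. We apply \eqref{eq:est2} in $B$, once to $u/\phi$ and once to $\phi/u$:
\[
\|w\|_{C^{k,\alpha}(B')}\le C\,\frac{\|u\|_B}{\|\phi\|_B},\qquad
\|1/w\|_{B'}\le C\,\frac{\|\phi\|_B}{\|u\|_B}.
\]
Therefore $w$ has no zeros in $B'$, and $\|\log(w/w(x))\|_{C^{k,\alpha}(B')}\le C$. Covering $B_{1/2}$ by a bounded number of such balls gives \eqref{eq:est3}. \qed

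\section{Uniform analyticity of the ratio}
For analytic coefficients, Theorem \ref{th:main} bounds each derivative of $w$ but does not control the growth of the constants with $k$. The next theorem does. It makes the analytic estimates of \cite{LM2} uniform with respect to the nodal set.

\begin{theorem}[Analyticity]\label{th:an}
Let Assumptions \ref{asm:op} and \ref{asm:dbl} hold. Suppose that the coefficients of $L$ and $L'$ extend holomorphically to $\{\zeta\in\C^n:\dist(\zeta,B_1)<1/\Lambda\}$, with modulus at most $\Lambda$. If $L'u=0$ in $B_1$ and $Z(\phi)\subset Z(u)$, then
\[
\|\partial^\beta w\|_{B_{1/2}}\le C^{|\beta|+1}\beta!\,\frac{\|u\|_{B_1}}{\|\phi\|_{B_1}}
\]
for every multi-index $\beta$, with $C$ depending only on $n$, $\Lambda$ and $N$.
\end{theorem}

The proof rests on the following lemma, which says that division is stable under perturbation of the level-set. We call a holomorphic function \emph{real} if it takes real values at real points.

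\begin{lemma}\label{lem:an}
Let $\phi_j\to\phi_\infty\not\equiv0$ uniformly on a complex ball $U$ centered at $0$, all these functions being real and holomorphic. Suppose that the lowest homogeneous Taylor term $P$ of $\phi_\infty$ satisfies $\Delta_SP=0$, with $S$ admissible. Then there are a complex neighborhood $U'$ of $0$ and a constant $C'$ such that the following holds for all large $j$. If $u$ is real, bounded and holomorphic on $U$, and vanishes at the real zeros of $\phi_j$, then $u/\phi_j$ is holomorphic on $U'$ and $\|u/\phi_j\|_{U'}\le C'\|u\|_U$.
\end{lemma}
\begin{proof}
Let $d=\deg P$. The case $d=0$ is clear, so let $d\ge1$.

\medskip\noindent\textbf{Step 1.} After a real rotation, $P(e_n)\neq0$. Write $\zeta=(\zeta',\zeta_n)$. Choose a disc $D=\{|\zeta_n|<\rho\}$ such that $0$ is the only zero of $\phi_\infty(0,\cdot)$ in $\overline D$. Then choose a polydisc $D'\subset\C^{n-1}$ centered at $0$ and $\eta>0$ such that $\overline{D'\times D}\subset U$ and $|\phi_\infty|\ge2\eta$ on $D'\times\partial D$. For large $j$, we have $|\phi_j|\ge\eta$ on this last set. Put $U'=D'\times D$.

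Let $\mathcal O$ be the ring of real holomorphic functions on $D'$, and let $\mathcal K$ be its field of fractions. The Weierstrass preparation and division theorems \cite[Chapter II]{GR} give, on $U'$,
\[
\phi_j=E_jF_j,\qquad u=Q_jF_j+R_j .
\]
Here $E_j$ and $Q_j$ are holomorphic and $E_j$ has no zeros. The polynomial $F_j\in\mathcal O[\zeta_n]$ is monic of degree $d$ with all its roots in $D$, and $R_j\in\mathcal O[\zeta_n]$ has degree less than $d$. Likewise $\phi_\infty=E_\infty F_\infty$, with $F_\infty(0,\zeta_n)=\zeta_n^d$. The power sums of the roots are contour integrals over $\partial D$, so $F_j\to F_\infty$.

Let $V$ be a monic factor of $F_j$ in $\mathcal K[\zeta_n]$. Wherever its coefficients are defined, its roots lie in $D$. Hence these coefficients are bounded by $(1+\rho)^d$, and they belong to $\mathcal O$ by the Riemann extension theorem.

\medskip\noindent\textbf{Step 2.} We claim that, for large $j$, no monic factor of $F_j$ of positive degree is nonnegative on $U'\cap\R^n$. Otherwise, along a subsequence, $F_j=V_j\tilde V_j$ with $V_j\ge0$ monic and of fixed positive degree. By Montel's theorem, we obtain in the limit $F_\infty=V\tilde V$, with $V\ge0$ monic and of positive degree. Since $V(0,\zeta_n)$ divides $\zeta_n^d$, we have $V(0)=0$.

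The lowest homogeneous Taylor term of $V$ is thus nonconstant and nonnegative on $\R^n$. It divides $P$, because $\phi_\infty=E_\infty V\tilde V$. This contradicts Lemma \ref{lem:BC}(a).

\medskip\noindent\textbf{Step 3.} By Step 2, $F_j$ has no repeated factor in $\mathcal K[\zeta_n]$, and each monic irreducible factor $V$ is negative at some real point of $U'$. On the other hand, $V(x',\rho)>0$ for real $x'$, since $V$ is monic with roots in $D$. Hence $V(x',\cdot)$ has a root in $(-\rho,\rho)$ for all $x'$ in a nonempty open set $\omega\subset\R^{n-1}$. At these roots $\phi_j$ vanishes, and so do $u$ and $R_j$.

If $V$ did not divide $R_j$ in $\mathcal K[\zeta_n]$, B\'ezout's identity would give $a_1V+a_2R_j=a_0$, with $a_1,a_2\in\mathcal O[\zeta_n]$ and $0\neq a_0\in\mathcal O$. Then $a_0$ would vanish on $\omega$, which is impossible. So every irreducible factor of $F_j$ divides $R_j$, and therefore $F_j$ does. By degree, $R_j=0$.

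Thus $u/\phi_j=Q_j/E_j$ is holomorphic on $U'$. The maximum principle in $\zeta_n$ bounds it by $\|u\|_U/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:an}]
Normalize $\|\phi\|_{B_1}=1$ and $\|u\|_{B_1}\le1$. By Cauchy's inequalities, it suffices to find $C$ such that, for each $x\in B_{1/2}$, the ratio extends holomorphically to the complex ball of center $x$ and radius $1/C$, with modulus at most $C$. Suppose that this fails for $C=j$, with data $L_j,L_j',\phi_j,u_j,x_j$.

By the interior analytic estimates for elliptic equations \cite[Section 7.5]{Hor}, $\phi_j$ and $u_j$ extend to a fixed complex neighborhood of $\overline{B_{3/4}}$, with uniform bounds. Along a subsequence, $x_j\to x_\infty$, the coefficients of $L_j$ converge to those of an operator $L_\infty$, and $\phi_j\to\phi_\infty$ locally uniformly in this neighborhood. We have $\phi_\infty\not\equiv0$ near $x_\infty$ by \eqref{eq:low}.

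Since $L_\infty\phi_\infty=0$, the lowest homogeneous term $P$ of $\phi_\infty$ at $x_\infty$ satisfies $\Delta_SP=0$ with $S=A_\infty(x_\infty)$. By Lemma \ref{lem:an}, the ratios $u_j/\phi_j$ are holomorphic and uniformly bounded on a fixed complex neighborhood of $x_\infty$ for large $j$. This is a contradiction.
\end{proof}

\section{Examples}

\subsection*{First example: the exponents are optimal}
Let
\[ g(\tau)=\tau+\frac{|\tau|^{k+\alpha}}{2k+2}, \]
so that $1/2\le g'\le3/2$ on $[-1,1]$. The matrix $A_g=\operatorname{diag}(1/g'(x_1),1,\dots,1)$ is of class $C^{k-1,\alpha}$.

Take first $L=L'=\dv(A_g\nabla\,\cdot\,)$, with $\phi=x_2$ and $u=x_2\,g(x_1)$. The ratio $g(x_1)$ is not in $C^{k,\alpha'}$ for any $\alpha'>\alpha$. So \eqref{eq:est2} cannot be improved.

Take next $L=\Delta$ and $L'=\dv(A_g\nabla\,\cdot\,)$, with $\phi=x_1$ and $u=g(x_1)$. The ratio $g(x_1)/x_1$ is not in $C^{k-1,\alpha'}$ for any $\alpha'>\alpha$. So the loss of one derivative in \eqref{eq:est1} does occur.

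\subsection*{Second example: the constants must depend on $N$}
The harmonic functions
\[ \phi=\cosh(\mu x_1)\sin(\mu x_2),\qquad u=e^{\mu x_1}\sin(\mu x_2) \]
have the same zeros, and $|u|\le2|\phi|$. Their ratio is $w=1+\tanh(\mu x_1)$. As $\mu\to\infty$, its $C^\alpha$ seminorm grows like $\mu^\alpha$, we have $\partial_1\log w(0)=\mu$, and there is a complex pole at distance $\pi/(2\mu)$ from the origin. None of our estimates can therefore hold with a constant independent of $N$.

\subsection*{Third example: smoothness of the numerator is not enough}
For a regular level-set, the Hardy inequality of \cite{DL} divides any function vanishing on $Z(\phi)$ at the cost of one derivative. Singular level-sets admit no such statement with a fixed loss. Let $d\ge3$ and
\[ \phi=\operatorname{Im}(x_1+ix_2)^d,\qquad u=\phi/|x| . \]
Then $u$ is of class $C^{d-2}$ and vanishes on $Z(\phi)$, but $u/\phi=1/|x|$ is unbounded. The equation for $u$ is what keeps the loss in \eqref{eq:est1} at one derivative, whatever the vanishing order of $\phi$.

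\section{Conclusions}
The ratio of two solutions is as regular at the singular points of a nodal set as at its regular points. This holds in any dimension and at any order, with constants that depend on the nodal set only through the doubling index. The argument resembles $\phi$-FEM: it approximates products with the level-set and divides only at the last step.

Two questions are left open. Our constants come from compactness, so we obtain no explicit dependence on $N$. The second example shows that the constant in the gradient bound for $\log|w|$ must grow at least linearly. Also, our proof uses the fact that $\phi w$ solves a uniformly elliptic equation. It does not cover the equations $\dv(|\phi|^aA\nabla w)=0$ with a general exponent $a$, which are treated in the plane in \cite{TTV2}.

\begin{thebibliography}{99}

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

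\bibitem{BC} M.~Brelot and G.~Choquet, \emph{Polyn\^omes harmoniques et polyharmoniques}, in Second colloque sur les \'equations aux d\'eriv\'ees partielles (Bruxelles, 1954), 1955, pp.~45--66.

\bibitem{Caf} L.~Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math., 130 (1989), pp.~189--213.

\bibitem{CFMS} L.~Caffarelli, E.~Fabes, S.~Mortola, and S.~Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J., 30 (1981), pp.~621--640.

\bibitem{DS} D.~De~Silva and O.~Savin, \emph{A note on higher regularity boundary Harnack inequality}, Discrete Contin. Dyn. Syst., 35 (2015), pp.~6155--6163.

\bibitem{DL} M.~Duprez and A.~Lozinski, \emph{$\phi$-FEM: a finite element method on domains defined by level-sets}, SIAM J. Numer. Anal., 58 (2020), pp.~1008--1028.

\bibitem{GL} N.~Garofalo and F.-H.~Lin, \emph{Unique continuation for elliptic operators: a geometric-variational approach}, Comm. Pure Appl. Math., 40 (1987), pp.~347--366.

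\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GR} R.~C.~Gunning and H.~Rossi, \emph{Analytic Functions of Several Complex Variables}, Prentice-Hall, 1965.

\bibitem{HL} Q.~Han and F.-H.~Lin, \emph{Elliptic Partial Differential Equations}, 2nd ed., Courant Lecture Notes 1, AMS, 2011.

\bibitem{Hor} L.~H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

\bibitem{KK} L.~V.~Kantorovich and V.~I.~Krylov, \emph{Approximate Methods of Higher Analysis}, Noordhoff, 1958.

\bibitem{LL} F.-H.~Lin and Z.~Lin, \emph{Boundary Harnack principle on nodal domains}, Sci. China Math., 65 (2022), pp.~2441--2458.

\bibitem{LM1} A.~Logunov and E.~Malinnikova, \emph{On ratios of harmonic functions}, Adv. Math., 274 (2015), pp.~241--262.

\bibitem{LM2} A.~Logunov and E.~Malinnikova, \emph{Ratios of harmonic functions with the same zero set}, Geom. Funct. Anal., 26 (2016), pp.~909--925.

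\bibitem{Man} D.~Mangoubi, \emph{A gradient estimate for harmonic functions sharing the same zeros}, Electron. Res. Announc. Math. Sci., 21 (2014), pp.~62--71.

\bibitem{Mur} B.~H.~Murdoch, \emph{A theorem on harmonic functions}, J. London Math. Soc., 39 (1964), pp.~581--588.

\bibitem{St} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{TTV1} S.~Terracini, G.~Tortone, and S.~Vita, \emph{Higher order boundary Harnack principle via degenerate equations}, Arch. Ration. Mech. Anal., 248 (2024), article 29.

\bibitem{TTV2} S.~Terracini, G.~Tortone, and S.~Vita, \emph{A priori regularity estimates for equations degenerating on nodal sets}, preprint, 2024.

\bibitem{TTV3} S.~Terracini, G.~Tortone, and S.~Vita, \emph{A priori H\"older estimates for equations degenerating on nodal sets}, preprint, 2025.

\end{thebibliography}
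\end{document}
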